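# $b$-functions and the integrability exponent of invariant eigendistributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real semisimple symmetric space, and for its tangent space, we determine the exponents $p$ for which all invariant eigendistributions are locally $L^p$. This gives the complete list of the symmetric spaces on which Harish-Chandra's regularity theorem holds. For a noncompact simple group the condition is $p<1+2/\nu$, where $\nu-1$ is the height of the highest restricted root.

## Introduction

Let $X=G/H$ be a real semisimple symmetric space and $\mathfrak q$ its tangent space. An *invariant eigendistribution* on $X$ is an $H$-invariant distribution on which the centre $Z(\mathfrak g)$ of the enveloping algebra acts by scalars. On $\mathfrak q$, the invariant operators with constant coefficients replace $Z(\mathfrak g)$. Relative characters and Fourier transforms of orbital integrals are the basic examples. When $X$ is a group, Harish-Chandra [HC] proved that these distributions are locally integrable.

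Galina and Laurent [GL] derived this from *tameness*, a lower bound for the roots of the $b$-functions of the Hotta–Kashiwara module. Laurent [La] then proved that all modules of (H-C)-type on a reductive Lie algebra are conic-tame. That class allows lower order terms and so reaches the group directly, but the proof is confined to groups. For a real simple group, the best general range known is $p<1+2/h$, with $h$ the absolute Coxeter number. It is due to [GL] on the Lie algebra and to Glazer, Gordon and Hendel [GGH] for characters. For $p$-adic groups, Tsai [Ts] has bounds in terms of rational nilpotent orbits, of the same shape as ours.

On other symmetric spaces the theorem can fail. Sekiguchi [Se] introduced the *nice* pairs, for which $\mathfrak q$ carries no eigendistribution supported on the singular set; see [LS] and [BNS] for algebraic proofs and extensions. Local integrability on the tangent space of a nice pair is due to Galina and Laurent (see [GL, §1.7] and the account in [Ha]).

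We have two aims. The first is to extend the integrability theorem of [La] to all symmetric pairs and make it optimal. We define a number $p(X)$ from the real nilpotent orbits and prove that all invariant eigendistributions are in $L^p_{loc}$ if and only if $p<p(X)$. The analogous statement holds on $\mathfrak q$. The operators of an (H-C)-system need no longer be invariant or analytic.

The second aim is to compute. We find $p(X)$ for all groups, which improves $1+2/h$ strictly for every simple group that is not quasi-split. We also list the spaces with $p(X)>1$. Besides the nice and the Riemannian ones, there are exactly three further irreducible families. The exponent of an individual eigendistribution is not studied here.

## 1. Scaling and $b$-functions.

We first recall the method of slices, then we use a $b$-function to expand the solutions of an (H-C)-system. The section ends with the corresponding statement on tame modules.

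### 1.1. Symmetric pairs and slices.

The standard facts in this paragraph are in [KR], [vD] and [Se].

Let $\mathfrak g=\mathfrak h\oplus\mathfrak q$ be a real reductive Lie algebra with an involution $\sigma$. A nondegenerate form $B$, invariant under $\mathfrak g$ and $\sigma$, identifies $\mathfrak q$ with its dual. Superscripts denote centralizers. Write $\mathfrak q=\mathfrak z\oplus\mathfrak q'$, with $\mathfrak z$ central and $\mathfrak q'\subset[\mathfrak g,\mathfrak g]$. A distribution on an open subset of $\mathfrak q$ is *invariant* if it is killed by the vector fields $\tau(Y):x\mapsto[Y,x]$, $Y\in\mathfrak h$.

Nilpotent elements lie in $\mathfrak q'$ by convention. They form finitely many orbits, over $\mathbb R$ and over $\mathbb C$. Each nilpotent $e$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\mathfrak h$ and $f\in\mathfrak q$ (the zero triple if $e=0$). We put
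$$t(e)=\tfrac12\operatorname{tr}(\operatorname{ad}h\,|\,\mathfrak h^e)\in\tfrac12\mathbb N,\qquad t(\mathfrak q)=\max_e t(e),\qquad n(\mathfrak q)=\dim\mathfrak q',$$
$$\kappa(\mathfrak q)=\frac{n(\mathfrak q)-t(\mathfrak q)}{t(\mathfrak q)},$$
with $\kappa=\infty$ if $t(\mathfrak q)=0$. When $\mathfrak q$ is fixed we write $t$ and $n$. The number $n-2t(e)$ is Sekiguchi's invariant of $e$.

The slice $\Sigma=e+\mathfrak q^f=\mathfrak z\times\Sigma'$ is transversal to the orbits. As $r\to0$ it is contracted to $e$ by
$$\rho_r=r\exp(-\tfrac12\log r\,\operatorname{ad}h),$$
with weights in $1+\frac12\mathbb N$. We have $\mathfrak q=[\mathfrak h,e]\oplus\mathfrak q^f$, and $\operatorname{ad}h$ is traceless on $\mathfrak h$ and on $\mathfrak q$. Hence $1-\frac12\operatorname{ad}h$ has trace $t(e)$ on $[\mathfrak h,e]$, and the total weight is
$$\dim\mathfrak q-t(e)\ \text{ on }\Sigma,\qquad n-t(e)\ \text{ on }\Sigma'.\tag{1}$$

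Let $S$ be a submanifold and $\mathfrak r\subset\mathfrak h$ a subspace such that $(Y,y)\mapsto\exp(Y)y$ gives local coordinates $\mathfrak r\times S$. An invariant $u$ does not depend on $Y$, so it has a restriction $u|_S$. Locally, boundedness and convergence in $\mathcal D'$ or in $L^p$ are equivalent for $u$ and $u|_S$. The *radial part* $P_S$ of an operator $P$ is obtained by dropping the terms containing $\partial_Y$ and setting $Y=0$. If $u$ and $Pu$ are invariant, then $(Pu)|_S=P_S(u|_S)$.

### 1.2. (H-C)-families.

Symbols are taken with respect to $D=-i\partial$. Fix homogeneous polynomials $Q_1,\dots,Q_l$, of degrees $d_i\ge1$, whose common zeros in $\mathfrak q_{\mathbb C}$ are nilpotent.

**Definition 1.2.1.** An *(H-C)-system* on an open set $\Omega\subset\mathfrak q$ consists of operators $P_i$ of order at most $d_i$, with smooth coefficients, whose symbols of order $d_i$ equal $Q_i(\xi)$ at all points $(x,\xi)$ with $[x,\xi]=0$.

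An *(H-C)-family* is a bounded set $\mathcal U\subset\mathcal D'(\Omega)$ of invariant distributions such that each $u\in\mathcal U$ satisfies
$$P_iu=c_iu_i,\qquad u_i\in\mathcal U,$$
for some (H-C)-system and some scalars $c_i$. We require the $c_i$ to be bounded, and the coefficients of the $P_i$ to be bounded in $C^\infty(\Omega)$, independently of $u$.

A single invariant solution of $P_iu=0$ is a family. This covers the solutions of the modules of [La].

**Lemma 1.2.2.** *Let $s\in\mathfrak q$ be semisimple. Restriction to $s+\mathfrak q^s$ takes an (H-C)-family to an (H-C)-family for the pair $\mathfrak g^s$, on the set of $y\in\mathfrak q^s$ such that $s+y\in\Omega$ and $\operatorname{ad}(s+y)$ is invertible on $[s,\mathfrak g]$.*

*Proof.* Take $\mathfrak r=[s,\mathfrak q]$. Then $[\mathfrak r,s+y]$ is the orthogonal complement of $\mathfrak q^s$. So the symbol of the radial part at $(y,\eta)$ is that of $P_i$ at $(s+y,\eta)$, which is $Q_i(\eta)$ if $[y,\eta]=0$. ∎

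### 1.3. Asymptotic expansions.

The use of the Fourier transform in the first assertion below comes from [GL].

**Lemma 1.3.1.** *Let $c\neq0$ be an invariant distribution on $\mathfrak q$, homogeneous of degree $\beta$ and killed by the $Q_i(D)$. Then $\beta\in-t+\frac12\mathbb N$. If $\beta=-t<0$, the singular support of $c$ contains a nilpotent $e$ with $t(e)=t$.*

*Proof.* The distribution $c$ is tempered. Its transform $\hat c$ is invariant, of degree $-\beta-\dim\mathfrak q$, and has nilpotent support. Take $e$ in an orbit of maximal dimension in this support. Near $e$, the restriction $\hat c|_\Sigma$ is a nonzero combination of derivatives $\partial^\alpha\delta_e$, and $\rho_r^*$ multiplies it by $r^{-\beta-\dim\mathfrak q}$. By (1), $\beta=-t(e)+\operatorname{wt}(\alpha)$ for each $\alpha$ that occurs. This proves the first assertion.

If $\beta=-t<0$, then $t(e)=t$, $e\ne0$ and $\alpha=0$. Near $e$, $\hat c$ is therefore a nonvanishing smooth density on the orbit. Its wave front set at $e$ is the whole conormal space $\mathfrak q^e\setminus0$, and contains $(e,-e)$. For a homogeneous distribution and $x,\xi\neq0$, one has $(x,\xi)\in WF(c)$ if and only if $(\xi,-x)\in WF(\hat c)$ [Hö, Theorem 8.1.8]. Hence $(e,e)\in WF(c)$. ∎

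For $z\in\mathfrak z$ put $u_{z,r}(x)=u(z+rx)$. For characters, expansions of the following kind go back to [BV].

**Proposition 1.3.2.** *Let $\mathcal U$ be an (H-C)-family near $0$. For $u\in\mathcal U$ and small $z\in\mathfrak z$, there are invariant distributions $c_0,\dots,c_K$ on $\mathfrak q$, killed by the $Q_i(D)$, such that*
$$r^{t}u_{z,r}=\sum_{k=0}^K c_k\log^k r+O(r^{1/4})\qquad(r\to0).$$
*The $c_k$ and the remainder are bounded in $\mathcal D'$ of every ball, uniformly in $u$ and $z$. The last nonzero $c_k$, if any, is homogeneous of degree $-t$.*

*Proof.* Let $I$ be the left ideal of the Weyl algebra generated by $\tau(\mathfrak h)$ and the $Q_i(D)$. The characteristic variety of the quotient lies in
$$\{(x,\xi):[x,\xi]=0,\ \xi\text{ nilpotent}\},\tag{2}$$
which has dimension $\dim\mathfrak q$. The quotient is thus holonomic, and its endomorphism algebra is finite dimensional. Right multiplication by the Euler field $E$ preserves $I$. So there is a polynomial $b\neq0$ with
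$$b(E)\equiv\sum A_iQ_i(D)\quad\bmod \mathcal D\tau(\mathfrak h).\tag{3}$$

The members of $\mathcal U$ have bounded order near $0$. Hence $u_{z,r}=O(r^a)$ uniformly, for some $a\in-t-\frac14-\frac12\mathbb N$. Since $z$ is central,
$$r^{d_i}P_i(z+rx,r^{-1}D)=Q_i(D)+rR_i,$$
where $R_i$ has bounded coefficients. The equations of the family give $Q_i(D)u_{z,r}=O(r^{a+1})$, and (3) gives
$$b(r\partial_r)u_{z,r}=O(r^{a+1}).$$

Choose $a'\in(a+\frac12,a+1)$ which is not the real part of a root of $b$. Variation of constants in this Euler equation yields, with uniform bounds, a finite expansion
$$u_{z,r}=\sum_{\operatorname{Re}\beta<a'}\ \sum_k c_{\beta,k}\,r^\beta\log^kr+O(r^{a'}),$$
where the $\beta$ are roots of $b$. Such an expansion is unique. So the $c_{\beta,k}$ are defined on all of $\mathfrak q$, invariant, and killed by the $Q_i(D)$. The identity $u_{z,r}(\lambda x)=u_{z,\lambda r}(x)$ shows that, for each $\beta$, the last nonzero coefficient is homogeneous of degree $\beta$.

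By Lemma 1.3.1, only exponents $\beta\in-t+\frac12\mathbb N$ occur. If $a<-t-\frac14$, we may therefore replace $a$ by $a+\frac12$ and start again. When $a=-t-\frac14$ we obtain the statement. ∎

### 1.4. Tame $\mathcal D$-modules.

This paragraph is not used later. It extends the main theorem of [La], in the analytic category, by adapting the method of [GL]. Here the pair, the dimensions and the traces are complex. The strata are the sets of elements with a given centralizer $\mathfrak g^s$ and nilpotent part $e$, up to conjugacy. Recall that a quasi-$b$-function is *tame* if its roots exceed the opposite of its total weight.

**Proposition 1.4.1.** *Let $(P_i)$ be an (H-C)-system on $\mathfrak q$ made of invariant holomorphic operators. The module $\mathcal D/\mathcal D(\tau(\mathfrak h),P_1,\dots,P_l)$ is holonomic. Along the stratum of $s+e$ it has a quasi-$b$-function of total weight $n(\mathfrak q^s)-t(e)$, with roots in $-t(\mathfrak q^s)+\frac12\mathbb N$. For a nice pair it is conic-tame.*

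*Proof.* The characteristic variety lies in (2). Taking radial parts, we may assume $s=0$. By the Nullstellensatz, suitable powers $Q'_j$ of the basic invariants of $\mathfrak q'$ are combinations of the $Q_i$ with invariant homogeneous coefficients. So the ideal contains invariant operators $Q'_j(D)+R_j$, where all terms of $R_j$ have degree greater than $-\deg Q'_j$ for the Euler field $E'$ of $\mathfrak q'$.

Write (3) on $\mathfrak q'$ for the $Q'_j$, with $b$ minimal. After averaging, $A_j$ is invariant and homogeneous of degree $\deg Q'_j$. The ideal then contains $b(E'-\frac12\tau(h))+\sum A_jR_j$, and the terms of the last sum are invariant and of positive degree. Its radial part on $\Sigma$ is a quasi-$b$-function equation for the action of $\rho_r$ on $\Sigma'$.

Each root $\beta$ of $b$ gives a nonzero invariant section of degree $\beta$ of the constant coefficient module. The Fourier transform of that module has nilpotent support. By Kashiwara's equivalence, the first part of the proof of Lemma 1.3.1 applies to this section, so $\beta\in-t+\frac12\mathbb N$.

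For a nice pair, Lemma 3.2.1 gives $t<n-t(e)$. Finally, each component of (2) is stable under the adjoint action and the dilations of $\mathfrak q'$, so the singular support is conic. ∎

## 2. Symmetric spaces.

### 2.1. Statement of the main theorem.

From now on $G$ is connected and semisimple with finite centre, $H$ is an open subgroup of $G^\sigma$, and $X=G/H$. A point $x=gH$ is *semisimple* if $\gamma=\operatorname{Ad}(g\sigma(g)^{-1})$ is semisimple. The *descendant* of $X$ at $x$ is then $\mathfrak q^\gamma$, with the pair $\mathfrak g^\gamma=\mathfrak h^\gamma\oplus\mathfrak q^\gamma$. The descendant of $\mathfrak q$ at a semisimple $s$ is $\mathfrak q^s$. Moving the point slightly shows that a descendant of a descendant is a descendant.

For $Z=X$ or $Z=\mathfrak q$ we set
$$p(Z)=\min\{\kappa(V): V\text{ a descendant of }Z\}.$$

**Theorem 2.1.1.** *Let $Z=X$ or $Z=\mathfrak q$, and let $1\le p<\infty$.*

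*(i) If $p<p(Z)$, every invariant eigendistribution on $Z$ is in $L^p_{loc}$. More generally, this holds on $X$ for every invariant $Z(\mathfrak g)$-finite distribution, and on $\mathfrak q$ for every invariant solution of an (H-C)-system.*

*(ii) If $p\ge p(Z)$, some invariant eigendistribution on $Z$ is not in $L^p_{loc}$. On $X$ it can be taken to be a relative character of an irreducible unitary representation. On $\mathfrak q$ it can be taken to be the Fourier transform of an invariant measure on one orbit.*

A relative character is a matrix coefficient of two $H$-fixed distribution vectors.

The next two theorems are proved in Section 3. For a noncompact real simple Lie algebra, let $\nu$ be one plus the height of the highest restricted root.

**Theorem 2.1.2.** *Regard a noncompact semisimple group $G$ as the symmetric space $(G\times G)/G$, with tangent space $\mathfrak g$. Then*
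$$p(G)=p(\mathfrak g)=1+2/\nu,$$
*where $\nu$ is the maximum over the noncompact simple ideals. In particular, all irreducible characters are in $L^p_{loc}$ for $p<1+2/\nu$, and some irreducible unitary character is not in $L^{1+2/\nu}_{loc}$.*

For $m\ge2$ the exponent is $2$ for $SO_0(m,1)$, and $5/3$ for $SU(m,1)$ and $Sp(m,1)$. The earlier bound $1+2/h$ tends to $1$ as $m$ grows.

Let $m_\alpha$ denote the multiplicities of the roots of a Cartan subspace of $\mathfrak q_{\mathbb C}$. The pair is *nice* if $m_\alpha+m_{2\alpha}\le2$ for all $\alpha$. An irreducible pair is *Riemannian* if the Killing form is definite on $\mathfrak q$.

**Theorem 2.1.3.** *All invariant eigendistributions on $X$ are locally integrable if and only if each irreducible factor of $(\mathfrak g,\mathfrak h)$ is of one of the following kinds:*

*(a) nice;*

*(b) Riemannian;*

*(c) the semisimple part of $\big(\mathfrak u(a+c,b;\mathbb F),\ \mathfrak u(a,b;\mathbb F)\oplus\mathfrak u(c;\mathbb F)\big)$, with $\mathbb F=\mathbb R,\mathbb C$ or $\mathbb H$ and $c\ge a+b$.*

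*The same criterion holds on $\mathfrak q$.*

### 2.2. Estimates below the critical exponent.

**Proposition 2.2.1.** *Let $\mathfrak q$ belong to a reductive pair, and let $1\le p<p(\mathfrak q)$. Let $x=s+e$ be a Jordan decomposition. An (H-C)-family defined near the segment $[s,x]$ is bounded in $L^p$ near $x$.*

*Proof.* We use induction on $n(\mathfrak q^s)$, then on $\dim\mathfrak q^x$. By Lemma 1.2.2 we may assume $s=0$, which changes neither number.

If $n=0$, the operators $Q_i(D)$ form an elliptic system, and $P_i-Q_i(D)$ has order less than $d_i$. A bound for the family in the Sobolev space $H^k_{loc}$ then gives one in $H^{k+1}_{loc}$. So the family is bounded in $C^\infty$.

Suppose $n>0$. Put $w=n-t(e)$, and choose $\varepsilon>0$ with $p(t+\varepsilon)<n-t\le w$. Let $v=u|_\Sigma$. For $(\zeta,y)$ in a compact subset of $\mathfrak z\times\Sigma'$, and for $z$ and $r$ small, we have
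$$u_{z,r}|_\Sigma(\zeta,y)=v(z+r\zeta,\rho_ry).\tag{4}$$
Indeed, the path $(r/\lambda)\rho_\lambda y$, $r\le\lambda\le1$, lies in one orbit and stays within $O(r)$ of $[0,e]$.

By Proposition 1.3.2, the distributions $r^{t+\varepsilon}u_{z,r}$ form an (H-C)-family on any given ball, for $z$ and $r$ small. A point $y\neq e$ of $\Sigma'$ either has a noncentral semisimple part, or is nilpotent with an orbit of larger dimension than that of $e$. The induction hypothesis therefore bounds the new family in $L^p$ on compact subsets of $\mathfrak z\times(\Sigma'\setminus\{e\})$.

Choose a compact $A\subset\Sigma'\setminus\{e\}$ whose images under the $\rho_{2^{-j}}$ cover a punctured neighbourhood of $e$. Using (4) and integrating in $z$, we get for a small $\delta$
$$\int_{|z|\le\delta}\int_{\rho_rA}|v|^p\le Cr^{\,w-p(t+\varepsilon)}.$$
Sum over $r=2^{-j}$. It follows that, away from $\mathfrak z\times\{e\}$, $v$ agrees with a function $v_0$ which is uniformly bounded in $L^p$ near $(0,e)$.

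It remains to show that $v-v_0=\sum a_\alpha(z)\partial^\alpha\delta_e(y)$ vanishes. Rescale as in (4) and test against $\varphi_1(\zeta)\varphi_2(y)$, where $\int\varphi_1=1$ and $\varphi_2=(y-e)^\alpha$ near $e$, in coordinates diagonalizing $\rho_r$. The result is
$$\pm\alpha!\;r^{-w-\operatorname{wt}(\alpha)}\int a_\alpha(z+r\zeta)\varphi_1(\zeta)\,d\zeta .$$
The contribution of $v$ is $O(r^{-t-\varepsilon})=o(r^{-w})$. That of $v_0$ is $o(r^{-w})$ in $L^1(dz)$, since $v_0$ is integrable. Letting $r\to0$ gives $a_\alpha=0$. ∎

**Lemma 2.2.2.** *Let $x\in X$ be semisimple, with descendant $V$. Near $0$, the map $y\mapsto\exp(y)x$, $y\in V$, is a transversal to the orbit $Hx$. Let $Q_i$ be real homogeneous generators of the invariant polynomials on $\mathfrak g$. The radial parts of the corresponding symmetric elements of $Z(\mathfrak g)$ form an (H-C)-system for the $Q_i|_V$.*

*Proof.* Write $x=gH$ and identify $T_xX$ with $\operatorname{Ad}(g)\mathfrak q$, the $(-1)$-eigenspace of $\gamma\sigma$. The normal space to the orbit is $\mathfrak q\cap\operatorname{Ad}(g)\mathfrak q=V$, on which $B$ is nondegenerate.

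Take $\mathfrak r=\mathfrak h\cap(\mathfrak g^\gamma)^\perp$. The involution attached to $\exp(y)x$ preserves $\mathfrak g^\gamma$, so the directions given by $\mathfrak r$ are orthogonal to the transversal at all its points. By the formula for the differential of the exponential, the symbol of the radial part is $Q_i\big(\frac{\operatorname{ad}y}{\sinh\operatorname{ad}y}\,\eta\big)$. This equals $Q_i(\eta)$ when $[y,\eta]=0$. ∎

### 2.3. The critical exponent.

Let $V$ belong to a reductive pair with $t=t(V)>0$. We call an invariant $u$, defined near $0$, *flat* if $r^tu_{0,r}|_\Sigma\to0$ for every slice $\Sigma$ at a nilpotent $e$ with $t(e)=t$.

In an (H-C)-family, this means that the $c_k$ of Proposition 1.3.2 vanish on these slices. The flat members therefore satisfy a uniform estimate
$$r^tu_{0,r}|_\Sigma=O(r^{1/4}).\tag{5}$$
Consequently, limits of flat members of one family are flat, and so are their combinations with absolutely summable coefficients.

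**Lemma 2.3.1.** *Let $u$ belong to an (H-C)-family near $0$. If $u$ is $L^p$ near $0$ for some finite $p\ge\max(1,\kappa(V))$, then $u$ is flat.*

*Proof.* The $c_k$ are invariant, so we may conjugate $e$ close to $0$. For a test function $\varphi$ on $\Sigma$, put $g_r(z)=r^t\langle u_{z,r}|_\Sigma,\varphi\rangle$. By (4) and Hölder's inequality, there is a compact $A\subset\Sigma'$ with
$$\int_{|z|\le\delta}|g_r|^p\le Cr^{\,pt-(n-t)}\int_{|z|\le2\delta}\int_{\rho_rA}|v|^p\longrightarrow0.$$
Along a sequence $r\to0$, we thus have $g_r(z)\to0$ for almost all $z$. For these $z$, Proposition 1.3.2 gives $|g_r(z)|\le Cr^{1/4}$ for all small $r$, with $C$ independent of $z$. By continuity this holds at $z=0$. ∎

Write $\|\cdot\|_{-k}$ for the norm dual to the $C^k$ norm on the test functions of a fixed neighbourhood of $0$.

**Proposition 2.3.2.** *Let $(P_i)$ be an (H-C)-system near $0\in V$, with $Q_i$ real and invariant. Let $v_j$ be invariant distributions such that*
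$$P_iv_j=\lambda_{ij}v_j,\quad\lambda_{ij}\in\mathbb R,\qquad\sum_j\|v_j\|_{-k}<\infty,\qquad\sum_jv_j=\delta_0 .$$
*Then some $v_j$ is not flat.*

*Proof.* Let $Q=(Q_1,\dots,Q_l)$, $N=\dim V$ and $M=2k+1$. For $R$ large put $\mu_j=(R^{-d_i}\lambda_{ij})_i$. For $\chi\in C_c^\infty((-1,1)^l)$ define distributions $W_{R,\chi}$ and $W_\chi$ by
$$\langle W_{R,\chi},\varphi\rangle=\sum_j\chi(\mu_j)\langle v_j,\varphi(R\,\cdot)\rangle,\qquad\langle W_\chi,\varphi\rangle=\int\chi(Q(\eta))\,\check\varphi(\eta)\,d\eta,$$
where $\varphi(y)=\int\check\varphi(\eta)e^{-iB(y,\eta)}d\eta$.

**1st step: $W_{R,\chi}\to W_\chi$ as $R\to\infty$.** Take a test function $\psi$ equal to $1$ near $0$, and put
$$f_\eta(y)=\psi(\sqrt R\,y)\,e^{-iRB(y,\eta)},\qquad L_i=R^{-d_i}\,{}^tP_i-Q_i(\eta).$$
For large $R$ we have $\varphi(Ry)=\int\check\varphi(\eta)f_\eta(y)\,d\eta$. In the estimates below, the constants grow at most polynomially in $\eta$.

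The symbol of $P_i$ at $y=0$ is $Q_i$. In the variable $\sqrt R\,y$, the operator $L_i$ therefore acts on the amplitude of $f_\eta$ as $R^{-1/2}$ times an operator with bounded smooth coefficients. Hence
$$(L^\alpha f_\eta)(0)=O(R^{-|\alpha|/2}),\qquad\|L^\alpha f_\eta\|_{C^k}=O(R^{k-|\alpha|/2}).$$
Moreover $(\mu_j-Q(\eta))^\alpha\langle v_j,f_\eta\rangle=\langle v_j,L^\alpha f_\eta\rangle$. Taylor's formula for $\chi$ at $Q(\eta)$ now gives
$$\begin{aligned}\sum_j\chi(\mu_j)\langle v_j,f_\eta\rangle&=\sum_{|\alpha|<M}\frac{\partial^\alpha\chi(Q(\eta))}{\alpha!}(L^\alpha f_\eta)(0)+O\big(R^{k-M/2}\|\chi\|_{C^M}\big)\\&=\chi(Q(\eta))+O\big(R^{-1/2}\|\chi\|_{C^M}\big).\end{aligned}$$
Integration against $\check\varphi$ proves the convergence, uniformly for $\|\chi\|_{C^M}\le1$.

**2nd step: if all $v_j$ are flat, so is $W_\chi$.** For fixed $R$, the distributions $v_j/\|v_j\|_{-k}$ with $\mu_j\in(-1,1)^l$ form an (H-C)-family. So $W_{R,\chi}$ is flat.

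The rescaled operator $R^{-d_i}P_i(y/R,RD)$ sends $W_{R,\chi}$ to $W_{R,\chi_i}$, where $\chi_i$ is $\chi$ times the $i$-th coordinate. Together with the first step, this shows that the $W_{R,\chi}$, for $R$ large and $\|\chi\|_{C^M}\le1$, form an (H-C)-family on the unit ball. By (5) the limit $W_\chi$ is flat.

**3rd step: $W_\chi$ is not flat if $\chi\ge0$ and $\chi(0)>0$.** Take $e$ with $t(e)=t$, and $\varphi$ with $\check\varphi\ge0$ and $\check\varphi(e)>0$. Then
$$\langle(W_\chi)_{0,r},\varphi\rangle=r^{-N}\int\chi(Q(\eta/r))\,\check\varphi(\eta)\,d\eta .$$
On $\Sigma$ we have $Q(\eta/r)=Q(\rho_r^{-1}\eta)$. So the invariant function $\chi(Q(\eta/r))$ is bounded below on $\rho_r(\omega)$, for a fixed neighbourhood $\omega$ of $e$ in $\Sigma$. By (1), the volume of this set is a constant times $r^{N-t}$. The pairing is therefore at least a positive constant times $r^{-t}$.

The $W_\chi$ with $|\chi|\le 1$ form an (H-C)-family for the operators $Q_i(D)$. By the lower bound, some coefficient $c_k$ in Proposition 1.3.2 is nonzero. The last one is homogeneous of degree $-t$. By Lemma 1.3.1 it is nonzero on the slice at some nilpotent $e'$ with $t(e')=t$. ∎

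### 2.4. Decomposition of a closed orbit.

We produce the $v_j$ from a relative trace formula on a compact quotient. The lattice comes from a variant of Borel's construction [Bo].

**Lemma 2.4.1.** *Let $V$ be a descendant of $X$ or of $\mathfrak q$. There are a totally real number field $k\subset\mathbb R$, $k\ne\mathbb Q$, and a $\sigma$-stable $k$-form of $\mathfrak g$, compact at all other real places, such that $V$ is the descendant at a point whose $\gamma$ (respectively $s$) is defined over $k$.*

*Proof.* We first show that a finite group $F$ of automorphisms of a compact semisimple algebra $\mathfrak u$ preserves a form $\mathfrak u_k$ over a totally real field, compact at every real place.

Let $\mathbf U$ be the automorphism group of the rational form of $\mathfrak u$ given by a Chevalley basis. The geometric components of $\operatorname{Hom}(F,\mathbf U)$ are the orbits of $\mathbf U^0$. Each has a real point, because a finite subgroup can be conjugated into the maximal compact subgroup $\mathbf U(\mathbb R)$. The component of the given inclusion is therefore defined over a totally real field, and has points at all its real places.

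A smooth geometrically irreducible variety with this property has a point over a totally real number field [MB, Théorème 1.3]. Two homomorphisms into $\mathbf U(\mathbb R)$ which are conjugate over $\mathbb C$ are conjugate in $\mathbf U(\mathbb R)$, by polar decomposition. This gives $\mathfrak u_k$, and we may enlarge $k$ so that $k\neq\mathbb Q$.

Now let $\mathbf D$ be the Zariski closure of $\gamma^{\mathbb Z}$, or of $e^{\mathbb R\operatorname{ad}s}$. It is a diagonalizable real algebraic group, inverted by $\sigma$. Let $\mathfrak l$ be its fixed algebra, and $\mathfrak z$ the intersection of $\mathfrak q$ with the centre of $\mathfrak l$. We have $s\in\mathfrak z$, respectively $\gamma=\gamma_0e^{2\operatorname{ad}z}$ with $z\in\mathfrak z$ and $\gamma_0\in\mathbf D(\mathbb R)$ of finite order.

By Mostow's theorem [Mo], some Cartan involution $\theta$ commutes with $\sigma$ and normalizes $\mathbf D$. Choose $m$ so that the $m$-torsion subgroup $\mathbf D_m$ of $\mathbf D(\mathbb C)$ has fixed algebra $\mathfrak l_{\mathbb C}$ and contains $\gamma_0$. The group $F=\langle\mathbf D_m,\sigma,\theta\rangle$ is finite and preserves the compact form $\mathfrak u$ attached to $\theta$.

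Take $c\in k$ positive at the given place and negative at the others, and put
$$\mathfrak g_k=\mathfrak u_k^{\theta}\oplus\sqrt{-c}\;\mathfrak u_k^{-\theta}.$$
This is a form of $\mathfrak g$, compact at the other places, over which $\sigma$, $\gamma_0$, $\mathfrak l$ and $\mathfrak z$ are defined.

Rational points are dense in $\mathfrak z$ and in the real points of the torus with Lie algebra $\mathfrak z$. Replace $s$ by a nearby rational point of $\mathfrak z$. In the case of $X$, replace $x$ by $\exp(z'-z)x$, with $z'$ near $z$ and $e^{2\operatorname{ad}z'}$ rational. The descendant does not change. ∎

**Proposition 2.4.2.** *At the point given by Lemma 2.4.1, there are eigendistributions $\Theta_j$, of the kind described in Theorem 2.1.1(ii), whose restrictions to the transversal $V$ satisfy the hypotheses of Proposition 2.3.2.*

*Proof.* Let $\Lambda\subset\mathfrak g_k$ be a lattice over the integers of $k$, and $\Gamma$ its stabilizer in $G$. An arithmetic subgroup of an anisotropic reductive group is cocompact [BHC]. Our groups are compact at the other places. So $\Gamma$ is discrete and cocompact in $G$, and $\Gamma\cap H$ is cocompact in $H$.

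*The case of $X$.* Let $x=gH$. The involution $\gamma\sigma$ is rational, so $\Gamma\cap gHg^{-1}$ is cocompact in $gHg^{-1}$. The orbits $\Gamma H$ and $\Gamma gH$ in $\Gamma\backslash G$ are thus compact. Let $\eta_1,\eta_2$ be their invariant measures and $\pi$ the regular representation. Put
$$T(\varphi)=\langle\pi(\varphi)\eta_2,\eta_1\rangle=\iint\sum_{\delta\in\Gamma}\varphi(y_1^{-1}\delta y_2)\,d\eta_1(y_1)\,d\eta_2(y_2).$$
This is a positive $H$-biinvariant measure on $G$, hence an invariant measure on $X$.

Let $\Pi_j$ be the projections of a decomposition of $L^2(\Gamma\backslash G)$ into irreducibles. Then $T=\sum\Theta_j$, with
$$\Theta_j(\varphi)=\langle\pi(\varphi)\Pi_j\eta_2,\Pi_j\eta_1\rangle.$$
Symmetric elements of $Z(\mathfrak g)$ act on these relative characters by real scalars. Put $\Delta=1-\sum Y_a^2$, for a basis $(Y_a)$ of $\mathfrak g$. By ellipticity, $\eta_i=\pi(\Delta)^mF_i$ with $F_i\in L^2$, for some $m$. For $\varphi$ supported in a fixed compact set,
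$$|\Theta_j(\varphi)|\le C\|\varphi\|_{C^{4m}}\|\Pi_jF_1\|\,\|\Pi_jF_2\|,$$
and the right side is summable in $j$.

*The case of $\mathfrak q$.* Choose $\Lambda$ containing $s$. The other places give a map $v\mapsto(v,\tilde v)$ which embeds $\Lambda\cap\mathfrak q$ as a lattice $L$ in $\mathfrak q\times\tilde{\mathfrak q}$. Here $\tilde{\mathfrak q}$ is Euclidean and $\Gamma\cap H$ acts on it orthogonally. Take a radial test function $\psi\ge0$ on $\tilde{\mathfrak q}$ with $\psi(\tilde s)>0$. Define $T$ by the first equality below; the second is Poisson summation:
$$T(\varphi)=\int_{(\Gamma\cap H)\backslash H}\sum_{v\in L}\psi(\tilde v)\,\varphi(y^{-1}v)\,dy=C\int_{(\Gamma\cap H)\backslash H}\sum_{\xi\in L^*}\hat\psi(\tilde\xi)\,\hat\varphi(y^{-1}\xi)\,dy .$$
Grouping the $\xi$ into orbits of $\Gamma\cap H$ gives $T=\sum\Theta_j$, where each $\Theta_j$ is the Fourier transform of an invariant measure on one orbit. The eigenvalues $Q_i(\pm\xi)$ are real. The norms are summable for a large order, by the decay of $\hat\psi$ and $\hat\varphi$.

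*Conclusion.* In both cases the support of $T$ is a locally finite union of compact pieces of $H$-orbits, and it contains the chosen point. Near that point, it therefore lies in a compact piece of its orbit. So $T|_V$ is a positive multiple of $\delta_0$ near $0$, and we normalize this multiple to $1$. The operators $P_i$ are the radial parts given by Lemmas 1.2.2 and 2.2.2. ∎

### 2.5. Proof of the main theorem.

On $\mathfrak q$, part (i) follows from Proposition 2.2.1.

On $X$, let $u$ be invariant and $Z(\mathfrak g)$-finite. By Lemma 2.2.2, the unit ball of the finite dimensional space $Z(\mathfrak g)u$ restricts to an (H-C)-family on the transversal at any semisimple point. So $u$ is $L^p$ near all semisimple points. By the Jordan decomposition, every point of $X$ has the form $\exp(e)x$, with $x$ semisimple and $e$ nilpotent in its descendant. Such a point has $H$-conjugates arbitrarily near $x$. This proves (i).

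For (ii), take a descendant $V$ with $\kappa(V)=p(Z)\le p$. Then $t(V)>0$. By Propositions 2.4.2 and 2.3.2, some $\Theta_j|_V$ is not flat. By Lemma 2.3.1, this $\Theta_j$ is not in $L^p_{loc}$. ∎

## 3. Computation of the exponent.

The numbers $n$ and $t$ are additive over irreducible factors, and each factor is the semisimple part of a descendant. So $p(Z)$ is the minimum of $\kappa$ over the irreducible factors of the descendants.

### 3.1. Semisimple groups.

*Proof of Theorem 2.1.2.* The descendants are the centralizers of semisimple elements. Let $\mathfrak l$ be a noncompact simple ideal of one of them. Grade it by the height of the restricted roots:
$$\mathfrak l=\bigoplus_{|j|<\nu(\mathfrak l)}\mathfrak l_j,\qquad\mathfrak n=\bigoplus_{j>0}\mathfrak l_j.$$

In the group case $t(e)=\frac12(\dim\mathfrak l-\dim\mathfrak l^e)$. Every nilpotent element is conjugate into $\mathfrak n$, so $\dim\mathfrak l^e\ge\dim\mathfrak l_0$. Equality holds for a sum of nonzero vectors, one from each simple restricted root space, since its $h$ acts on $\mathfrak l_j$ by $2j$. Thus
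$$\kappa(\mathfrak l)=1+\dim\mathfrak l_0/\dim\mathfrak n .$$
The same argument shows that $2\nu(\mathfrak l)-2$ is the largest $j$ with $(\operatorname{ad}e)^j\neq0$ on $\mathfrak l$ for some nilpotent $e\in\mathfrak l$. Hence $\nu(\mathfrak l)\le\nu$.

Reeder [Re, Theorem 1] proved that an automorphism of order $m$ of a complex simple Lie algebra has a fixed algebra of dimension at least $1/m$ times the number of roots. Apply this to the grading modulo $\nu(\mathfrak l)$, on each simple factor of $\mathfrak l_{\mathbb C}$. We get $\nu(\mathfrak l)\dim\mathfrak l_0\ge2\dim\mathfrak n$. So $p(G)$ and $p(\mathfrak g)$ are at least $1+2/\nu$.

If $\mathfrak l$ is quasi-split, $\mathfrak l_0$ is a Cartan subalgebra and $\nu(\mathfrak l)$ is the Coxeter number, so $\kappa(\mathfrak l)=1+2/\nu(\mathfrak l)$. Every other noncompact simple algebra descends to a quasi-split one with the same restricted root system, by iterating the following inclusions. In each, the smaller algebra is the derived algebra of the centralizer of a circle.

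$$\mathfrak{sl}_m(\mathbb H)\supset\mathfrak{sl}_m(\mathbb C),\qquad\mathfrak{sp}(a,b)\supset\mathfrak{su}(a,b),\qquad\mathfrak{so}^*(2m)\supset\mathfrak{su}(\lceil m/2\rceil,\lfloor m/2\rfloor),$$
$$\mathfrak{su}(a,b)\supset\mathfrak{su}(a-1,b)\ \ (a\ge b+2),\qquad\mathfrak{so}(a,b)\supset\mathfrak{so}(a-2,b)\ \ (a\ge b+3),$$
$$\mathfrak f_{4(-20)}\supset\mathfrak{sp}(2,1),\qquad\mathfrak e_{6(-26)}\supset\mathfrak{sl}_3(\mathbb H),\qquad\mathfrak e_{6(-14)}\supset\mathfrak{su}(4,2),$$
$$\mathfrak e_{7(-25)}\supset\mathfrak{so}^*(12),\qquad\mathfrak e_{8(-24)}\supset\mathfrak e_{7(-5)}\supset\mathfrak e_{6(2)}.$$

This proves the formula. The relative characters of irreducible unitary representations of $G\times G$ are multiples of irreducible unitary characters of $G$. So the last assertion follows from Theorem 2.1.1. ∎

### 3.2. The pairs of Theorem 2.1.3 satisfy $p>1$.

The inequality $\kappa>1$ means $2t<n$. We check it for the listed pairs and their descendants.

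**Lemma 3.2.1.** *For a nice semisimple pair with $\mathfrak q\ne0$, we have $2t(e)<n$ for all nilpotent $e$.*

*Proof.* If $\mathfrak q^e$ contains no nonzero semisimple element, this is Sekiguchi's theorem ([Se, Theorem 6.3]; see also [LS, §2]).

Otherwise some semisimple $s\neq0$ in $\mathfrak q$ commutes with the triple. On $\mathfrak v=[s,\mathfrak g]$, the map $\operatorname{ad}s$ commutes with the triple and exchanges the two eigenspaces of $\sigma$. So $\mathfrak v$ contributes $\frac12\dim\mathfrak v$ to $n$, and $\frac12(\dim\mathfrak v-\dim\mathfrak v^e)$ to $2t(e)$. The centre of $\mathfrak g^s$ contributes at least $1$ to $n$ and nothing to $t(e)$. We conclude by induction, applied to the nice pair $[\mathfrak g^s,\mathfrak g^s]$. ∎

Over $\mathbb C$, a semisimple $\gamma$ lies in the torus of a Cartan subspace [Ri]. So the descendants of a nice space $X$ are nice. A Riemannian pair has no nonzero nilpotent element.

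In case (c), $\mathfrak q=\operatorname{Hom}_{\mathbb F}(E_2,E_1)$, where $E_1$ has dimension $m=a+b$ and $E_2$ is definite of dimension $c\ge m$. Put $d=\dim_{\mathbb R}\mathbb F$. If $e$ is nilpotent, $e^2$ is self-adjoint and nilpotent on $E_2$, hence zero there. So $e$ has $j\le m/2$ Jordan blocks of size three, and its other blocks have size one.

The element $h$ vanishes on $E_2$. Its positive eigenspaces in $\mathfrak h$ are killed by $e$. The eigenvalue $2$ has multiplicity $dj(m-2j)$, and the eigenvalue $4$ has multiplicity $\frac12dj(j-1)+(d-1)j$. For $j\ge1$ we obtain
$$2t(e)=2j\big(d(m-j)+d-2\big)<dm^2\le n .$$

To find the descendants, put $J=s$ in the case of $\mathfrak q$. In the case of $X$, put $J=g_1-g_1^{-1}$, where $g_1=g\sigma(g)^{-1}$ is taken in the unitary group. The operator $J$ is semisimple and skew-adjoint, and maps each of $E_1$, $E_2$ into the other. Since $E_2$ is definite, $J^2$ has real eigenvalues. Each eigenspace with nonzero eigenvalue meets $E_1$ in a definite subspace, and contributes only Riemannian factors.

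The kernel of $s$ gives a pair of kind (c), with the same value of $c-m$. In the case of $X$, $\ker J$ is the sum of the $(\pm1)$-eigenspaces of $g_1$. If $\epsilon$ is the reflection defining $\sigma$, then $g_1\epsilon$ is conjugate to $\epsilon$. Comparing traces shows that the $(-1)$-eigenspace meets $E_1$ and $E_2$ in equal dimensions. So both eigenspaces give pairs of kind (c).

Thus $p(\mathfrak q)\ge p(X)>1$ for all the listed pairs.

### 3.3. The other pairs.

Let the pair be irreducible, neither nice nor Riemannian, with $p(\mathfrak q)>1$. We show that it is of kind (c). By Theorem 2.1.1, this completes the proof of Theorem 2.1.3. We use the tables of multiplicities in [He, Ch. X] and the list of real forms in [Be].

**Lemma 3.3.1.** *Suppose $\mathfrak z=0$. Let $\mu:\mathfrak q\to\mathbb R^d$ be a quadratic map, equivariant for an orthogonal action of $H$. Assume that $\mu^{-1}(0)$ consists of nilpotent elements and contains a point where $\mu$ is a submersion. If $n\ge4d$, then $\kappa(\mathfrak q)\le1$.*

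*Proof.* We may take this point $e$ in an orbit which is open in $\mu^{-1}(0)$. Then $d\mu_e$ identifies the normal space of the orbit with $\mathbb R^d$. The element $h$ acts on $\mathbb R^d$ skew-symmetrically and with real eigenvalues, hence trivially. So $\mu\circ\rho_r=r^2\mu$, and (1) gives $n-t(e)=2d$. ∎

The following therefore cannot occur as factors of descendants:

1. a pair of rank one with $B$ indefinite on $\mathfrak q$ and $n\ge4$ (take $\mu(x)=B(x,x)$);
2. a complex pair of rank one and complex dimension at least $4$, viewed as real (take the complex quadratic form);
3. the pair with $\mathfrak h=\mathfrak s(\mathfrak{gl}_1(\mathbb F)\oplus\mathfrak{gl}_c(\mathbb F))$ and $\mathfrak q=\mathbb F^c\oplus(\mathbb F^c)^*$, for $\mathbb F=\mathbb R,\mathbb H$ and $c\ge2$ (take the pairing with values in $\mathbb F$);
4. the pair with $\mathfrak h=\mathfrak{so}^*(2)\oplus\mathfrak{so}^*(2c)$ and $\mathfrak q=\mathbb H^c$, for $c\ge3$ (take the skew-Hermitian form, $d=3$).

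Call an indivisible root *heavy* if $m_\alpha+m_{2\alpha}\ge3$. Our pair has a heavy root. By item 2 its complexification is irreducible, and by item 1 its rank is at least two.

**Types AIII, BDI and CII.** With one exception, $\mathfrak h$ is the stabilizer of a decomposition $E_1\oplus E_2$, where $k=\dim E_2-\dim E_1\ge0$. Split off from $E_1$ and $E_2$ subspaces of equal dimension, nondegenerate if there is a form, and take $s$ generic on their sum. The pair attached to the complements then occurs in the descendant at $s$.

In this way the real and quaternionic linear forms lead to item 3, the forms $\mathfrak{so}^*$ to item 4, and the real symplectic forms to item 1. The exception is $\mathfrak h=\mathfrak{sp}(m,\mathbb C)$. It descends in the same way to $m=1$, where $\mathfrak q=\mathbb R^{3,1}$, which is item 1.

There remain the Hermitian forms over $\mathbb F$. Suppose $k\ge1$ and $E_2$ is indefinite. We obtain an indefinite factor of rank one and dimension $(k+1)\dim_{\mathbb R}\mathbb F$. This is at least $4$, because the pair is not nice, so it is item 1.

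If $k=0$, then $\mathbb F=\mathbb H$. If both spaces are indefinite, we descend to $E_1=E_2=\mathbb H^{1,1}$. At an isometry between them we find the factor $\mathbb R^{1,4}$ of traceless Hermitian operators, again item 1. In all remaining cases the pair is of kind (c).

**The remaining types.** These are AII, DIII with $\mathfrak g_{\mathbb C}=\mathfrak{so}_{2m}$ and $m\ge5$, EIII, EIV, EVI, EVII and EIX. We show that none occurs. In each of them the heavy roots span the dual of the Cartan subspace, and cannot be divided into two nonempty orthogonal subsets.

The form $B$ is indefinite on $\mathfrak q$, so its real null cone is Zariski dense in the complex one. As the rank is at least two, this cone contains a regular semisimple element. Its centralizer in $\mathfrak q$ is a real Cartan subspace $\mathfrak a$ on which $B$ is indefinite. Real roots are orthogonal to imaginary roots. Hence some heavy root satisfies $\bar\alpha\neq\pm\alpha$.

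Pass to the semisimple part of the descendant at a generic point of $\ker\alpha\cap\ker\bar\alpha$. It has rank two. If its root system is reducible, it is item 2. If the system is $B_2$, the type is BDI and $\alpha$ is short. This descendant must then be of kind (c). But there the short roots are the eigenvalues of $s\in\mathfrak a$, which are real or imaginary, a contradiction.

So the system is $A_2$, or it is $BC_2$ and the type is DIII with $m=5$ or EIII. All indivisible roots are now heavy. Take a Cartan involution $\theta$ which commutes with $\sigma$ and preserves $\mathfrak a$. Let $\mathfrak q_\pm$ be its eigenspaces, with $\pm B>0$ on $\mathfrak q_\pm$, and write $\mathfrak a=\mathbb Ra_+\oplus\mathbb Ra_-$ accordingly.

By item 1, the rank one factor of $\mathfrak q^{a_\pm}$, when present, is definite. It contains $a_\mp$, so it lies in $\mathfrak q_\mp$. Hence $\mathbb Ra_\pm$ is maximal abelian in $\mathfrak q_\pm$. Both $\mathfrak q_+$ and $\mathfrak q_-$ are therefore tangent spaces of Riemannian symmetric spaces of rank one.

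In type $A_2$, both have dimension at least two, so $a_\pm$ is conjugate to $-a_\pm$ under the identity component of $H$. The cubic invariant thus vanishes at $a_+$ and at $a_-$. But one of them lies on a wall, where this invariant is nonzero.

In type $BC_2$, the complex roots contribute equally to $\mathfrak q_+$ and $\mathfrak q_-$, and the roots vanishing on $a_+$ and on $a_-$ have the same multiplicities. So $\dim\mathfrak q_\pm=n/2$, which is $10$ or $16$. The algebra $\mathfrak h$ is noncompact, of dimension $25$ or $46$, with a centre of dimension one.

If this centre is compact, $\mathfrak q_-$ is Hermitian of rank one, hence tangent to $\mathbb{CP}^5$ or $\mathbb{CP}^8$. This requires $\dim\mathfrak h^\theta\ge25$ or $64$ respectively, which is impossible.

So $\mathfrak h$ is a Levi factor of a real parabolic subalgebra. The Satake diagrams leave $\mathfrak g=\mathfrak{so}(5,5)$, $\mathfrak e_{6(6)}$ and $\mathfrak e_{6(-26)}$. The first two are split, and two strongly orthogonal roots of the nilradical show that $\mathfrak q_+$ has rank two.

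For $\mathfrak e_{6(-26)}$, the restricted root system is $A_2$ with multiplicity $8$. The space $\mathfrak q$ is the sum of the root spaces of $\pm\beta_1,\pm\beta_2$, for a suitable basis $\beta_1,\beta_2$. Let $e$ be a sum of nonzero root vectors for $\beta_1$ and $\beta_2$. Then $\mathfrak h^e$ contains the root space of $\beta_1+\beta_2$, on which $h$ acts by $4$. Thus $2t(e)\ge32=n$, which excludes the last case. ∎
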